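\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}

\begin{document}

\begin{center}
{\LARGE\bf Dense Sketches and Rectangular Matrix Products\\[4pt]
in $O(nd\log\log m)$ Operations}

\vspace{.5cm}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
A Gaussian sketch compresses a constrained least-squares problem to its
statistical dimension, but the direct product of an $m\times n$ sketch with an
$n\times d$ data matrix takes order $mnd$ operations. We show that the factor $m$
can be replaced by $\log\log m$. For every $\alpha<2/7$ and
$m\le\min\{n,d\}^\alpha$, an arbitrary $m\times n$ matrix can be multiplied by an
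arbitrary $n\times d$ matrix, exactly, in $O(nd\log\log m)$ arithmetic
operations. The same holds for the product of an $n\times m$ and an $m\times d$
matrix. We also determine the bilinear rank of these products, including its
leading constant: it is $(1+o(1))nd$. For $n=d$, these results improve
Coppersmith's bound of $O(n^2\log^2 n)$ multiplications for $\alpha<0.172$, both
in the cost and in the range of $\alpha$. We give consequences for sketched
convex programs, Fourier sketches, support vector machines and low-rank matrix
estimation.
\end{abstract}

\section{Introduction}

Many large convex programs can be solved approximately by first multiplying their
data by a random matrix with few rows. Two quantities govern the cost of this
approach: the number $m$ of rows, and the work needed to form the product.
Pilanci and Wainwright~\cite{PW} bounded the first for least squares over an
arbitrary convex set, showing that a sub-Gaussian sketch needs a number of rows
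proportional to the squared Gaussian width of a tangent cone. For an $n\times d$
data matrix, however, they charge such a sketch $O(mnd)$ operations. This cost is
their reason for turning to Hadamard and Fourier sketches, which take
$O(nd\log m)$ operations~\cite{AL} and require a separate analysis.

In this paper, we show that when $m$ is a small power of the dimensions, speed
requires no structure in the sketch. \emph{Every} $m\times n$ matrix can be
applied to the data in $O(nd\log\log m)$ operations, which is within a doubly
logarithmic factor of reading the data. The product is exact, so every
statistical or privacy guarantee for Gaussian sketches applies unchanged.

The question is equally one about rectangular matrix multiplication. Consider the
product of an $n\times m$ and an $m\times n$ matrix, for which $n^2$
multiplications are necessary. Brockett and Dobkin~\cite{BD} showed that
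$n^2+o(n^2)$ multiplications suffice for logarithmic $m$.
Coppersmith~\cite{Cop82} obtained $O(n^2\log^2n)$ multiplications for
$m\le n^{0.172}$, and Williams~\cite{Wil} verified that this algorithm runs in
total time $n^2\operatorname{polylog}(n)$. Bounds with polylogarithmic overhead
remain in use for sketching; see, for example,~\cite{FW}. Later work enlarged the
range to $n^{0.294}$~\cite{Cop97} and $n^{0.321}$~\cite{VXXZ}, at the price of an
overhead $n^{o(1)}$. The recent bound $\omega\le9/4$~\cite{OAI} likewise concerns
the exponent. We know of no earlier algorithm using $o(n^2\log n)$ operations
for $m=n^\alpha$ with a fixed $\alpha>0$, and of none with polylogarithmic
overhead beyond Coppersmith's range.

Our proof builds on several earlier ideas. The starting identity and the hashing
argument are due to Coppersmith and Winograd~\cite{CW}, with parameters as
in~\cite{Cop97}. The reuse of independent products in a recursion, and the
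identity behind Lemma~\ref{LemEnd}, come from Sch\"onhage~\cite{Sch}. We separate
the terms of a tensor power into those near a given output and those of atypical
weight. This is the mechanism of the non-rigidity proofs in~\cite{AW,Alm}. As we
recall it, Alman and Vassilevska Williams~\cite{AVW} use such a separation, for
Sch\"onhage's identity, to compute selected entries of a thin product. Finally,
we distribute terms among coordinates by an erasure code, as is done in
homomorphic secret sharing~\cite{FIKW}, and we realize the code by Valiant's
superconcentrators~\cite{Val}.

Two steps turn these ingredients into our bound. First, the terms near an output
form another matrix product with a smaller inner dimension. This gives a
recursion of depth $O(\log\log m)$. Second, all remaining terms can be summed at
constant amortized cost per output, however large the tensor power.

Section~\ref{SecMain} describes the computational model and states the main
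results, and Section~\ref{SecConcrete} works out some consequences.
Sections~\ref{SecProofs} and~\ref{SecSharp} contain the proofs, and
Section~\ref{SecDisc} discusses what remains open. Two standard lemmas and the
implementation details are in the appendices.

\section{Statement of main results}\label{SecMain}

\subsection{Problem formulation}

Given $A\in\R^{n\times d}$, $y\in\R^n$, a convex set $\mathcal C\subseteq\R^d$ and
a sketch $S\in\R^{m\times n}$, the original and sketched programs are
\[
x^*\in\arg\min_{x\in\mathcal C}\|Ax-y\|_2^2
\qquad\text{and}\qquad
\widehat x\in\arg\min_{x\in\mathcal C}\|SAx-Sy\|_2^2 .
\]
Following~\cite{PW}, we call $\widehat x$ \emph{$\delta$-optimal} if
$\|A\widehat x-y\|_2\le(1+\delta)\|Ax^*-y\|_2$. Our concern is the cost of
computing $SA$.

A \emph{linear operation} computes $\lambda u+\lambda'u'$ from two available
values $u,u'$, where $\lambda,\lambda'$ are constants. A \emph{bilinear algorithm}
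has three phases. It applies linear operations to each of its two input matrices
separately. It then performs \emph{multiplications}, each between a value derived
from the first input and a value derived from the second. Finally, it applies
linear operations to the results. Our operation counts include all three phases.
The least possible number of multiplications is the \emph{rank} of the problem.
We write $[k]=\{1,\dots,k\}$, and read $\log\log m$ as $1$ when $m<16$.

\subsection{Guarantees for rectangular products}

\begin{theorem}[Rectangular products]\label{ThmMain}
For every $\alpha\in(0,2/7)$ and $\varepsilon>0$ there are constants $C$ and
$\nu_0$ with the following property. If $m\le\min\{n,d\}^\alpha$, then each of the
products
\[
XY\quad(X\in\R^{n\times m},\ Y\in\R^{m\times d})
\qquad\text{and}\qquad
SA\quad(S\in\R^{m\times n},\ A\in\R^{n\times d})
\]
is computed by a bilinear algorithm with rational constants that uses
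\begin{enumerate}
\item[(a)] at most $C\,nd\log\log m$ operations in total, and
\item[(b)] at most $(1+\varepsilon)nd$ multiplications, provided that
$\min\{n,d\}\ge\nu_0$.
\end{enumerate}
\end{theorem}

The $nd$ entries of $XY$ are linearly independent bilinear forms, so at least $nd$
multiplications are needed. The two products are transposes of one another (see
Section~\ref{SecThm}) and have the same rank. By part~(b), this rank is
$(1+o(1))nd$. Thus multiplying a matrix by $m$ vectors takes asymptotically as
many multiplications as multiplying it by one.

The theorem does not depend on unit-cost arithmetic with very long numbers. For
integer inputs of $O(\log(nd))$ bits, the exact product can be computed in expected
time $O(nd\log\log m)$ with words of $O(\log(nd))$ bits, including all
preprocessing. See Appendix~\ref{AppRAM}.

\subsection{Guarantees for Gaussian sketches}

Let $\mathcal K$ be the tangent cone of $\mathcal C$ at $x^*$, and let
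\[
\mathbb W(A\mathcal K)=\Ex\sup\{|\langle \xi,z\rangle| : z\in A\mathcal K,\
\|z\|_2=1\},\qquad \xi\sim N(0,I_n).
\]

\begin{corollary}\label{CorConvex}
There are universal constants $c_0,c_1,c_2>0$ for which the following holds. Fix
$\alpha<2/7$, let $\delta\in(0,1)$, and let $S$ have independent standard Gaussian
entries, where
\[
c_0\,\delta^{-2}\,\mathbb W^2(A\mathcal K)\le m\le\min\{n,d\}^\alpha .
\]
Then $(SA,Sy)$ can be formed in $O(nd\log\log m)$ operations, and $\widehat x$ is
$\delta$-optimal with probability at least $1-c_1e^{-c_2m\delta^2}$.
\end{corollary}

The accuracy statement is Theorem~1 of~\cite{PW}. The cost follows from
Theorem~\ref{ThmMain}, since $Sy$ takes only $O(mn)$ operations. The same cost
applies to any other sketch, including one chosen after looking at the data.

\section{Some concrete instantiations}\label{SecConcrete}

In this section $\alpha<2/7$ is fixed, and implied constants depend only on
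$\alpha$.

\subsection{$\ell_1$-constrained least squares}

Suppose that $\mathcal C$ is an $\ell_1$-ball and that $x^*$ is a $k$-sparse point
of its boundary. Write $a_j$ for the columns of $A$, and put
$\gamma_k^-=\min\{\|Az\|_2^2:\|z\|_2=1,\ \|z\|_1\le2\sqrt k\}$. By Corollary~3(a)
of~\cite{PW}, the accuracy guarantee above holds with $m$ of order
\[
\frac{k\log d}{\delta^2}\cdot\frac{\max_j\|a_j\|_2^2}{\gamma_k^-}.
\]
If this $m$ is at most $\min\{n,d\}^\alpha$, then forming a Gaussian sketch and
evaluating $T$ gradients of the sketched objective takes $O(nd\log\log m+Tmd)$
operations. The corresponding first term in~\cite{PW} is $ndm$ for Gaussian
sketches and $nd\log m$ for Hadamard sketches.

\subsection{Fourier sketches of a single vector}

Theorem~\ref{ThmMain} needs many columns. When the rows of the sketch factorize,
one long vector can supply them.

\begin{corollary}
Let $m\le n^{\alpha/2}$. Given $x\in\mathbb C^n$ and arbitrary
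$\zeta_1,\dots,\zeta_m\in\mathbb C$, the sums $\sum_{u=0}^{n-1}x_u\zeta_j^u$ for
$j\in[m]$ can be computed exactly in $O(n\log\log m)$ arithmetic operations. In
particular, this applies to any $m$ coefficients of the discrete Fourier
transform, given the roots of unity.
\end{corollary}

\begin{proof}
Let $q=\lceil\sqrt n\rceil$ and pad $x$ with zeros. For $0\le u,v<q$, set
$A_{uv}=x_{u+qv}$ and $S_{ju}=\zeta_j^u$. The $j$th sum equals
$\sum_v\zeta_j^{qv}(SA)_{jv}$. Since $m\le q^\alpha$, Theorem~\ref{ThmMain} applies
to the four real products that make up $SA$. The remaining work is $O(mq)$.
\end{proof}

\subsection{Support vector machines and low-rank matrix estimation}

The dual of a support vector machine is specified by the Gram matrix of the
samples. For $d$ samples with $p\le d^\alpha$ features, Theorem~\ref{ThmMain} gives
this matrix, and hence all squared pairwise distances, in $O(d^2\log\log p)$
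operations.

Next consider weighted low-rank approximation in factored form, with loss
$\frac12\sum_{i,j}\Omega_{ij}(XY-Z)_{ij}^2$, where $X\in\R^{n\times r}$ and
$Y\in\R^{r\times d}$. Let $\Delta$ be the entrywise product of $\Omega$ and $XY-Z$.
The two gradients are $\Delta Y^T$ and $X^T\Delta$. For
$r\le\min\{n,d\}^\alpha$, three applications of Theorem~\ref{ThmMain} give the loss
and both gradients in $O(nd\log\log r)$ operations.

\section{Proofs of main results}\label{SecProofs}

The proof has an algebraic part, which supplies one identity of constant size,
and an algorithmic part, which evaluates high tensor powers of that identity. We
state the two parts, deduce the theorem, and then prove them.

\subsection{Main argument}

A bilinear form in variables $x$ and $y$ has \emph{rank at most $g$} if it is a sum
of $g$ terms, each a linear form in $x$ times a linear form in $y$. The tensor
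product of forms is given by the Kronecker product of their coefficient matrices,
so ranks multiply. A product of \emph{shape} $\langle a,b,c\rangle$ multiplies an
$a\times b$ matrix by a $b\times c$ matrix.

\begin{definition}
Consider $K$ products of shape $\langle a,b,a\rangle$ on disjoint sets of
variables. Put $E=Ka^2$, and list their entries as bilinear forms $F_1,\dots,F_E$.
A \emph{splitting} with parameters $(K,a,b,g,V)$ is an identity with rational
coefficients
\begin{equation}\label{EqSplit}
F_e=R_e+\sum_{v=1}^VB_{ev}P_v\qquad(e\in[E]),
\end{equation}
where each $R_e$ has rank at most $g$, each $P_v$ has rank at most one, and
$g,V\ge1$.
\end{definition}

Thus each entry is a short inner product of its own, plus a combination of $V$
shared products. There is no sparsity requirement on the matrix $B$.

\begin{proposition}[Existence of splittings]\label{PropSplit}
For every integer $h\ge4$ there is a splitting with
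\begin{equation}\label{EqParams}
b=a^{2/7},\qquad 8g\le b^{1/h},\qquad V\le4^{-h}E .
\end{equation}
\end{proposition}

Fix $h$ and such a splitting. For $U\subseteq[k]$, consider arrays $f_U$ with $k$
indices, of which those in $U$ range over $[V]$ and the others over $[E]$. Let
$B_Uf_U\in\R^{[E]^k}$ be the result of applying $B$ along every index in $U$.
Define the linear map
\[
\Phi_{k,s}\colon\ (f_U)_{U\subseteq[k],\,|U|\ge s}\ \longmapsto\
\sum_{|U|\ge s}B_Uf_U .
\]
By~\eqref{EqParams}, the number of its inputs is
\begin{equation}\label{EqInputs}
\sum_{|U|\ge s}V^{|U|}E^{k-|U|}\le2^k4^{-hs}E^k .
\end{equation}

\begin{proposition}[Constant cost per output]\label{PropDecode}
For every integer $r\ge1$, the map $\Phi_{hr,2r}$ can be evaluated on $r$ unrelated
inputs with at most $C_1hV\cdot rE^{hr}$ linear operations in total, where $C_1$
is universal.
\end{proposition}

The point is that the cost per output does not grow with $r$. Now set
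\[
\beta=\frac27\Big(1-\frac3h\Big)\ge\frac1{14},
\qquad\text{so that}\qquad b^{1-3/h}=a^\beta .
\]
Let $N_0$ be a positive integer, to be chosen later. A \emph{problem of level $k$}
is a product of shape $\langle N_k,m_k,N_k\rangle$, where
\[
N_k=N_0a^k,\qquad m_k=\lfloor a^{\beta k}\rfloor .
\]
The next lemma lowers the level by a constant fraction, while barely increasing
the total number of output entries.

\begin{lemma}[One stage]\label{LemStage}
Let $0<\kappa\le1/4$ satisfy $E^\kappa\le a^{1/2}$. Let $\ell=hr\le\kappa k$, where
$r\ge1$ is an integer. Then $K^\ell$ problems of level $k$ reduce to between
$E^\ell$ and $(1+2^{-\ell})E^\ell$ problems of level $k-\ell$. The reduction acts
linearly on the left factors, on the right factors and on the results. It uses at
most $C_2K^\ell N_k^2$ operations, where $C_2$ depends only on $h$ and the
splitting.
\end{lemma}

\begin{proof}
For $\mathbf e\in[E]^\ell$, put
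$F_{\mathbf e}=F_{e_1}\otimes\dots\otimes F_{e_\ell}$. These forms are the entries
of $K^\ell$ products of shape $\langle a^\ell,b^\ell,a^\ell\rangle$ on disjoint
variables. Expand each factor by~\eqref{EqSplit}, and sort the terms by the set $U$
of positions at which the shared part is chosen. This gives
\begin{equation}\label{EqPower}
F_{\mathbf e}=G_{\mathbf e}+\sum_{|U|\ge2r}(B_Uf_U)_{\mathbf e}.
\end{equation}
Here, with tensor factors kept in their original order,
\[
G_{\mathbf e}=\sum_{|U|<2r}\ \bigotimes_{t\in U}(F_{e_t}-R_{e_t})
\bigotimes_{t\notin U}R_{e_t},
\qquad
f_U\big((v_t)_{t\in U},(e_t)_{t\notin U}\big)
=\bigotimes_{t\in U}P_{v_t}\bigotimes_{t\notin U}R_{e_t}.
\]
Each $F_e-R_e$ has rank at most $b+g\le2b$. Hence every $G_{\mathbf e}$, and every
entry of every $f_U$, has rank at most
\begin{equation}\label{EqRank}
2^\ell(2b)^{2r}g^\ell\le(4g)^\ell b^{2\ell/h}\le2^{-\ell}b^{3\ell/h}.
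\end{equation}
There are $E^\ell$ forms $G_{\mathbf e}$. By~\eqref{EqInputs}, the arrays $f_U$ with
$|U|\ge2r$ have at most $2^{-\ell}E^\ell$ entries altogether.

We apply~\eqref{EqPower} to blocks. Since $b^\ell\le a^{k/14}\le a^{\beta k}$, the
integer $m'=\lceil m_k/b^\ell\rceil$ is at most $2a^{\beta k}b^{-\ell}$. After
padding with zeros, cut each left factor into an $a^\ell\times b^\ell$ array of
blocks of size $N_{k-\ell}\times m'$. Cut each right factor correspondingly. An
identity of bilinear forms remains valid when the variables are replaced by such
blocks. By concatenation, a form of rank $\rho$ becomes a single product of shape
$\langle N_{k-\ell},\rho m',N_{k-\ell}\rangle$. By~\eqref{EqRank}, its inner
dimension is at most
\[
2^{-\ell}b^{3\ell/h}\cdot2a^{\beta k}b^{-\ell}\le a^{\beta(k-\ell)} .
\]
After padding, each of our forms is therefore a problem of level $k-\ell$.

It remains to count operations. Note that $E^\ell N_{k-\ell}^2=K^\ell N_k^2$. A new
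problem has $2N_{k-\ell}m_{k-\ell}$ input entries. Each is a linear form in at most
$(Kab)^\ell\le E^\ell$ old entries. Since $\ell\le k/4$,
\[
m_{k-\ell}E^\ell\le a^{2(k-\ell)/7+k/2}\le a^{k-\ell}\le N_{k-\ell}.
\]
So all the new inputs together cost at most $4E^\ell N_{k-\ell}^2$ operations.

Once the new problems are solved, we evaluate~\eqref{EqPower} at each of the
$N_{k-\ell}^2\ge r$ positions within a block. We group the positions into at most
$2N_{k-\ell}^2/r$ batches of size $r$, padding the last batch, and apply
Proposition~\ref{PropDecode} to each. Including the addition of $G_{\mathbf e}$,
this costs at most $(2C_1hV+1)E^\ell N_{k-\ell}^2$ operations.
\end{proof}

\subsection{Proof of Theorem~\ref{ThmMain}}\label{SecThm}

We first treat $XY$. Assume $\varepsilon\le1$ and put $\nu=\min\{n,d\}$. If
$\nu<\nu_0$, then $m$ is bounded and the direct algorithm proves~(a). We may
therefore take $\nu$ large.

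\paragraph{Choice of constants.}
Choose $h\ge4$ with $\beta>\alpha$, fix a splitting from
Proposition~\ref{PropSplit}, and put $\sigma=1-\alpha/\beta$. Choose $\kappa$ as in
Lemma~\ref{LemStage}, and so small that $(2K)^\kappa\le a^\sigma$. Next choose an
integer $k_*\ge h/\kappa$ with
\[
\sum_{k>k_*}2^{-\kappa k/2}\le\varepsilon .
\]
Finally, choose $N_0$ so that $\langle N_0,m_{k_*},N_0\rangle$ has rank at most
$(1+\varepsilon)N_0^2$. This is possible by Lemma~\ref{LemEnd} below. All these
constants depend only on $\alpha$ and $\varepsilon$.

\paragraph{Initial problems.}
Let $k_0\ge0$ be the least integer with $m_{k_0}\ge m$. Then
$a^{k_0}\le am^{1/\beta}\le a\nu^{1-\sigma}$. Cutting $X$ by rows and $Y$ by columns,
and padding with zeros, gives
\[
Z_0=\lceil n/N_{k_0}\rceil\,\lceil d/N_{k_0}\rceil
\]
problems of level $k_0$. For large $\nu$, we have
$Z_0N_{k_0}^2\le(1+\varepsilon)nd$ and
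\begin{equation}\label{EqMany}
Z_0\ge\Big(\frac{\nu^\sigma}{N_0a}\Big)^2\ge\nu^\sigma\ge a^{\sigma k_0}
\ge(2K)^{\kappa k_0}.
\end{equation}

\paragraph{Recursion.}
Suppose that we have $Z_j\ge Z_0$ problems of level $k_j>k_*$. Put
\[
\ell_j=h\lfloor\kappa k_j/h\rfloor\in[\kappa k_j/2,\ \kappa k_j],
\qquad k_{j+1}=k_j-\ell_j .
\]
Add dummy problems to make their number a multiple of $K^{\ell_j}$.
By~\eqref{EqMany}, this increases the number by a factor of at most
$1+2^{-\ell_j}$. Applying Lemma~\ref{LemStage} to each group leaves
$Z_{j+1}\ge Z_j$ problems of level $k_{j+1}$, where
\[
Z_{j+1}N_{k_{j+1}}^2\le(1+2^{-\ell_j})^2Z_jN_{k_j}^2 .
\]
The levels at which we perform a stage are distinct integers larger than $k_*$, so
$\sum_j2^{-\ell_j}\le\varepsilon$. Hence $Z_jN_{k_j}^2\le e^{3\varepsilon}nd$
throughout, and every stage costs $O(nd)$ operations. Moreover,
$k_{j+1}\le(1-\kappa/2)k_j$ and $k_0=O(\log m)$. The level is therefore at most $k_*$
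after $O(\log\log m)$ stages.

\paragraph{Final problems.}
At this point we cut the remaining problems into at most
$e^{3\varepsilon}nd/N_0^2$ products of shape $\langle N_0,m_{k_*},N_0\rangle$. Each
takes a constant number of operations, of which at most $(1+\varepsilon)N_0^2$ are
multiplications. No multiplications occur elsewhere. We have thus used
$O(nd\log\log m)$ operations and at most $e^{4\varepsilon}nd$ multiplications.
Rescaling $\varepsilon$ proves the claim for $XY$.

\paragraph{Transposition.}
Put $X=S^T$, and compute the linear forms in $X$ as before. With these values fixed,
the rest of the algorithm is a weighted acyclic graph that computes the linear map
$Y\mapsto XY$. Each coefficient of this map is a sum, over paths, of products of
edge weights. Reversing all edges therefore computes the adjoint map
$A\mapsto X^TA=SA$. The reversed graph can be evaluated with $O(1)$ operations per
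edge. Its multiplications are the edges weighted by forms in $X$, so their number
is unchanged. This is the transposition principle~\cite[Chapter~13]{BCS}, and it
completes the proof. \qed

\subsection{Proof of Proposition~\ref{PropDecode}}

The following consequence of the existence of superconcentrators is proved in
Appendix~\ref{AppMDS}.

\begin{lemma}\label{LemMDS}
There is a universal constant $C_0$ such that, for all $1\le r\le k$, some
$r\times k$ integer matrix $\Gamma$ has all its $r\times r$ submatrices invertible
and can be applied with $C_0k$ linear operations.
\end{lemma}

Put $\ell=hr$. For $0\le i\le r$, let $\tau_i$ be the cost of $r$ evaluations of
$\Phi_{\ell-i,2r-i}$, divided by the number $rE^{\ell-i}$ of outputs. We must show
that $\tau_0=O(hV)$.

For $i=r$, we compute each term $B_Uf_U$ separately, one index at a time. Each new
entry costs $V$ operations, and the size of the array at least doubles at each
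step. Adding up the terms gives
\begin{equation}\label{EqBase}
\tau_r\le3V2^\ell .
\end{equation}

Now let $i<r$, and put $k=\ell-i$ and $s=2r-i>r$. Denote the $r$ inputs by
$(f_U^t)_U$, for $t\in[r]$, and take $\Gamma$ from Lemma~\ref{LemMDS}. Every set $U$
that occurs has at least $r$ elements. By inverting $r$ of the columns of $\Gamma$
indexed by $U$, we find arrays $\widetilde f_U^{\,j}$, for $j\in[k]$, such that
\[
f_U^t=\sum_{j=1}^k\Gamma_{tj}\widetilde f_U^{\,j}\quad\text{for all }t,
\qquad\text{and}\qquad
\widetilde f_U^{\,j}=0\quad\text{for }j\notin U .
\]
By~\eqref{EqInputs}, this takes at most $r^22^{-\ell}E^k\le rE^k$ operations for all
$U$ together. The required outputs are now
\begin{equation}\label{EqKey}
\sum_UB_Uf_U^t=\sum_{j=1}^k\Gamma_{tj}\,B_{\{j\}}w^j,
\qquad\text{where}\qquad
w^j=\sum_{U\ni j}B_{U\setminus\{j\}}\widetilde f_U^{\,j}.
\end{equation}
In $w^j$, the $j$th index is left untouched and ranges over $[V]$. For each of its
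values, the corresponding slice of $w^j$ is an evaluation of $\Phi_{k-1,s-1}$.

We evaluate~\eqref{EqKey} from the inside out.
\begin{itemize}
\item There are $kV\le hV\cdot r$ slices, which fit into $hV$ batches of size $r$.
They cost at most $hV\,\tau_{i+1}\,rE^{k-1}\le2^{-h}\tau_{i+1}\,rE^k$ operations,
since $hV/E\le h4^{-h}\le2^{-h}$.
\item Applying the $k$ maps $B_{\{j\}}$ costs at most $kVE^k\le hV\,rE^k$ operations.
\item Applying $\Gamma$ at each of the $E^k$ positions costs at most
$C_0kE^k\le C_0h\,rE^k$ operations.
\end{itemize}
Altogether, $\tau_i\le2^{-h}\tau_{i+1}+h(V+C_0)+1$. Iterating $r$ times and
using~\eqref{EqBase}, we obtain $\tau_0\le3V+2h(V+C_0)+2$. \qed

\subsection{Proof of Proposition~\ref{PropSplit}}

We start from a triangular identity with nine outputs and nine products. We split
a tensor power of it, and then select outputs that form matrix products.

\subsubsection{A triangular identity}

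In variables $x_0,\dots,x_7$ and $y_0,\dots,y_7$, define
\[
z_0=x_0y_0,\qquad z_i=x_0y_i+x_iy_0\quad(i\in[7]),\qquad z_8=\sum_{i=1}^7x_iy_i .
\]
For an indeterminate $\lambda$, put $p_0=x_0y_0$ and
\[
p_i=(x_0+\lambda x_i)(y_0+\lambda y_i)\quad(i\in[7]),\qquad
p_8=\Big(x_0+\lambda^2\sum_{i=1}^7x_i\Big)\Big(y_0+\lambda^2\sum_{i=1}^7y_i\Big).
\]
Expanding shows that
\[
p_0,\qquad\frac{p_i-p_0}{\lambda},\qquad
\sum_{i=1}^7\frac{p_i-p_0}{\lambda^2}-\frac{p_8-p_0}{\lambda^3}
\]
are polynomials in $\lambda$ with constant terms $z_0$, $z_i$ and $z_8$,
respectively. Give the symbol $0$ weight zero, the symbols in $[7]$ weight one, and
the symbol $8$ weight two. The expression for $z_c$ then involves only $p_c$ and
products of smaller weight.

\subsubsection{Splitting a tensor power}

Let $M=18q$, where the integer $q$ will be large. For a string
$c\in\{0,\dots,8\}^M$, let $|c|$ be its total weight, and put
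$z_c=\bigotimes_tz_{c_t}$ and $p_c=\bigotimes_tp_{c_t}$. Taking tensor products of
the expressions above gives
\begin{equation}\label{EqTri}
z_c=\text{the constant term of }\ \sum_uL_{cu}(\lambda)\,p_u(\lambda),
\end{equation}
where the $L_{cu}$ are Laurent polynomials with integer coefficients. If
$L_{cu}\ne0$, then $u$ differs from $c$ in at most $|c|-|u|$ positions. Each of the
two linear factors of $p_u$ has degree at most $2M$ in $\lambda$. Hence the
contribution of $u$ to~\eqref{EqTri} is a linear combination of $(2M+1)^2$ forms of
rank at most one, and these forms do not depend on $c$.

Fix $\gamma\in(0,1/2)$, and consider strings $c$ with $|c|=M$. We take as shared
products $P_v$ all the forms arising from strings $u$ with $|u|\le(1-\gamma)M$. The
weight of a uniformly random symbol lies in $[0,2]$ and has mean one. Hoeffding's
inequality therefore gives
\begin{equation}\label{EqV}
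V\le(2M+1)^2\,9^Me^{-\gamma^2M/2}.
\end{equation}
Every other $u$ that contributes to $z_c$ differs from $c$ in fewer than $\gamma M$
positions. Writing $H$ for the binary entropy, the sum $R_c$ of these contributions
has rank at most
\begin{equation}\label{Eqg}
g=(2M+1)^2\,2^{(H(\gamma)+3\gamma)M}.
\end{equation}

\subsubsection{Selecting matrix products}

The variables of the tensor power are indexed by strings in $\{0,\dots,7\}^M$. The
\emph{support} of a variable is the set of nonzero positions of its string. Call a
pair of sets $I,J\subseteq[M]$ \emph{admissible} if $|I|=|J|=9q$ and $|I\cap J|=2q$.
Its \emph{pattern} is $\mathbf 1_I+\mathbf 1_J\in\{0,1,2\}^M$. The number of
patterns is
\[
D=\frac{(18q)!}{(2q)!\,(14q)!\,(2q)!}.
\]
The next lemma is an instance of the hashing method of~\cite{CW}. It is proved in
Appendix~\ref{AppHash}.

\begin{lemma}\label{LemHash}
There are $K\ge De^{-o(q)}$ admissible pairs $(I_s,J_s)$ such that
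$\mathbf 1_{I_{s'}}+\mathbf 1_{J_{s''}}=\mathbf 1_{I_s}+\mathbf 1_{J_s}$ holds only
when $s'=s''=s$.
\end{lemma}

In particular, the sets $I_s$ are distinct, and so are the sets $J_s$. Set to zero
every $x$-variable whose support is not some $I_s$, and every $y$-variable whose
support is not some $J_s$. Arrange the $x$-variables with support $I_s$ in a matrix
$X_s$, with rows indexed by $[7]^{I_s\setminus J_s}$ and columns by
$[7]^{I_s\cap J_s}$. Arrange the $y$-variables with support $J_s$ in a matrix $Y_s$,
with rows indexed by $[7]^{I_s\cap J_s}$ and columns by $[7]^{J_s\setminus I_s}$.

Let $c$ be a string whose vector of weights is
$\mathbf 1_{I_s}+\mathbf 1_{J_s}$, so that $|c|=M$. In any monomial of $z_c$, the
indicators of the two supports add up to this vector. By Lemma~\ref{LemHash}, only
the supports $I_s$ and $J_s$ survive. Therefore $z_c$ is the entry of $X_sY_s$ in row
$c|_{I_s\setminus J_s}$ and column $c|_{J_s\setminus I_s}$, and every entry arises in
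this way.

Setting variables to zero does not increase any rank. We thus have a splitting with
$a=7^{7q}$ and $b=7^{2q}=a^{2/7}$ that satisfies~\eqref{EqV} and~\eqref{Eqg}. By
Stirling's formula,
\[
E=K\,7^{14q}\ge9^Me^{-o(q)} .
\]
Choose $\gamma$ so small that $18(H(\gamma)+3\gamma)<2(\log_27)/h$. For large $q$,
the bound~\eqref{Eqg} then gives $8g\le b^{1/h}$, and~\eqref{EqV} gives
$V\le4^{-h}E$. \qed

\section{Sharpening the multiplication count}\label{SecSharp}

If the final problems in Section~\ref{SecThm} are solved directly, we obtain
part~(a) of the theorem with $O(nd)$ multiplications. The leading constant in
part~(b) needs the following fact about a bounded inner dimension. It is known
from~\cite{BD}; we include a proof based on Sch\"onhage's identity~\cite{Sch}.

\begin{lemma}\label{LemEnd}
For every $m$ and $\varepsilon>0$, there is an $N_0$ such that
$\langle N_0,m,N_0\rangle$ has rank at most $(1+\varepsilon)N_0^2$ over the
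rationals.
\end{lemma}

\begin{proof}
Take an integer $L\ge(2m+2)/\varepsilon$. Let $i$ range over $\{-1,1\}^L$ and $j$ over
$\{0,\dots,m\}^L$, and let the subscript $-t$ denote deletion of coordinate $t$. We
compute $L$ products $X_tY_t$ of inner dimension $m$, in which the rows of $X_t$ are
indexed by $i_{-t}$ and the columns of $Y_t$ by $j_{-t}$. Extend the matrices by
$X_t(\cdot,0)=0$ and $Y_t(0,\cdot)=-\sum_{\mu=1}^mY_t(\mu,\cdot)$. Define
\[
u_t(i,j)=i_tX_t(i_{-t},j_t),\qquad v_t(i,j)=i_tY_t(j_t,j_{-t}),\qquad
u=\sum_tu_t,\qquad v=\sum_tv_t .
\]
Let $\Ex_t$ denote the average over $(i_t,j_t)$. The function $u_t$ has mean zero in
$i_t$, and $v-v_t$ does not depend on $i_t$. The function $v_t$ has mean zero in
$j_t$, and $u-u_t$ does not depend on $j_t$. Consequently,
\[
\Ex_t[uv]-\Ex_t[u]\,\Ex_t[v]=\Ex_t[u_tv_t]=\frac{(X_tY_t)(i_{-t},j_{-t})}{m+1}.
\]
We therefore obtain all $L(2m+2)^{L-1}$ entries with one multiplication each, plus
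$(2m+2)^L$ multiplications for the function $uv$. This is at most $1+\varepsilon$
per entry. For $N_0=L(2m+2)^{L-1}$, the product $\langle N_0,m,N_0\rangle$ can be cut
exactly into groups of $L$ such products.
\end{proof}

\section{Discussion}\label{SecDisc}

For $m\le\min\{n,d\}^\alpha$ and $\alpha<2/7$, we have determined the rank of a
rectangular product up to a factor $1+o(1)$, and its total cost up to a factor
$O(\log\log m)$. In this range, a convex program can be given a fully Gaussian
sketch for little more than the cost of reading its data.

We have not proved a total cost of $O(nd)$. Each stage of our recursion touches
every output, and we do not know how to merge the stages. The exponent $2/7$ comes
from Proposition~\ref{PropSplit}, and we leave open whether the theorem holds
throughout the interior of the range in which $n^{2+o(1)}$ operations suffice.
Finally, the result is asymptotic. Its constants are very large, and we make no
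claim about floating-point stability.

\appendix

\section{Proof of Lemma~\ref{LemHash}}\label{AppHash}

Each pattern comes from $Q=\binom{14q}{7q}$ admissible pairs. We have
$D\le(9^{18}/7^{14})^q$ and $9^{18}/7^{14}<222000<2^{18}$. Hence
$D\le\binom{18q}{9q}$ for large $q$. By symmetry, a given first or second component
then belongs to at most $DQ/\binom{18q}{9q}\le Q$ admissible pairs. Say that two
distinct admissible pairs \emph{conflict} if they have the same first component,
second component or pattern. Each pair conflicts with at most $3Q$ others.

Choose a prime $p\in[6Q,12Q]$. By Behrend's theorem~\cite{Beh}, there is a set
$\Lambda\subseteq\mathbb Z_p$ of size $p^{1-o(1)}$ in which
$\theta_1+\theta_2=2\theta_3$ implies $\theta_1=\theta_2=\theta_3$. Draw
$\xi\in\mathbb Z_p^M$ and $\eta,\eta'\in\mathbb Z_p$ uniformly and independently, and
put
\[
\phi_1(I)=\langle\xi,\mathbf 1_I\rangle+\eta,\qquad
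\phi_2(J)=\langle\xi,\mathbf 1_J\rangle+\eta' .
\]
The sum $\phi_1(I)+\phi_2(J)$ depends only on the pattern. Call an admissible pair
\emph{alive} if $\phi_1(I)=\phi_2(J)\in\Lambda$. This event has probability
$|\Lambda|/p^2$ and is independent of $\xi$.

If two conflicting pairs $(I,J)$ and $(I',J')$ are both alive, then all four hash
values coincide. In that case $\xi$ is orthogonal to $\mathbf 1_I-\mathbf 1_{I'}$ and
to $\mathbf 1_J-\mathbf 1_{J'}$, one of which is nonzero. So, given that a pair is
alive, some conflicting pair is alive with probability at most $3Q/p\le1/2$. Keep
the alive pairs that conflict with no other alive pair. For some outcome, their
number is at least
\[
\frac{DQ|\Lambda|}{2p^2}\ge De^{-o(q)} .
\]
Suppose that three kept pairs satisfy
$\mathbf 1_{I_{s'}}+\mathbf 1_{J_{s''}}=\mathbf 1_{I_s}+\mathbf 1_{J_s}$. Then
$(I_{s'},J_{s''})$ is admissible, and
$\phi_1(I_{s'})+\phi_2(J_{s''})=2\phi_1(I_s)$. By the choice of $\Lambda$, this pair
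is alive. It shares a component or a pattern with each of the three kept pairs, so
it equals all three. \qed

\section{Proof of Lemma~\ref{LemMDS}}\label{AppMDS}

For every $k$, there is a directed acyclic graph with $k$ inputs, $k$ outputs and at
most $C_0k$ edges, in which any set of inputs can be joined to any equally large set
of outputs by vertex-disjoint paths~\cite{Val}. Such a graph can be constructed in
time polynomial in $k$~\cite{GG}.

Give each edge an indeterminate weight. For $t\in[r]$ and $j\in[k]$, let
$\Gamma_{tj}$ be the sum, over paths from input $j$ to output $t$, of the product of
the weights. The matrix $\Gamma$ can be applied with one linear operation per edge.
Fix $r$ inputs. Set the weights to one on $r$ disjoint paths from these inputs to the
first $r$ outputs, and to zero elsewhere. The corresponding submatrix becomes a
permutation matrix. Thus every $r\times r$ minor is a nonzero polynomial, even modulo
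any prime, and its degree is at most $C_0k^2$. Some integer weights make all these
minors nonzero. \qed

\section{Implementation with short words}\label{AppRAM}

Suppose that the inputs are integers of $O(\log(nd))$ bits. We work modulo a prime
$p$ of $O(\log(nd))$ bits. We take $p$ larger than $nd$, than twice the absolute value
of every possible output, and than the denominators of the finitely many constants
in Proposition~\ref{PropSplit} and Lemma~\ref{LemEnd}. Such a prime can be found in
expected polylogarithmic time, and the result modulo $p$ determines the exact
product.

Consider a stage with parameter $\ell$. We draw the weights in
Appendix~\ref{AppMDS} uniformly modulo $p$, and repeat if some minor vanishes. By the
Schwartz--Zippel lemma, an attempt fails with probability at most
$C_0\ell^22^\ell/p$. The stage also needs the coefficients of the linear forms in
Lemma~\ref{LemStage}, and the list of operations for one batch in
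Proposition~\ref{PropDecode}. Given the weights, these tables and their transposes
can be written down in time $C_3^\ell$, where $C_3$ depends only on $h$ and the
splitting.

Since $\ell\le\kappa k_0$ and $a^{k_0}\le\nu$, we may decrease $\kappa$ so that
$C_3^\ell\le\nu$ and each attempt succeeds with probability at least $1/2$.
Preprocessing then takes $o(nd)$ expected time. The algorithm runs the stored lists
over all groups and block positions, with a constant amount of index arithmetic per
operation. Its running time is therefore $O(nd\log\log m)$.

\begin{thebibliography}{99}\small

\bibitem{AL} N.~Ailon and E.~Liberty. Fast dimension reduction using Rademacher
series on dual BCH codes. \emph{Discrete Comput. Geom.} 42, 2009.

\bibitem{Alm} J.~Alman. Kronecker products, low-depth circuits, and matrix rigidity.
\emph{STOC}, 2021. arXiv:2102.11992.

\bibitem{AVW} J.~Alman and V.~Vassilevska Williams. Truly subquadratic 3SUM and truly
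subcubic APSP via triangles in sparse lopsided graphs. Preprint, 2026. (Cited from
memory; no result from it is used here.)

\bibitem{AW} J.~Alman and R.~Williams. Probabilistic rank and matrix rigidity.
\emph{STOC}, 2017.

\bibitem{Beh} F.~Behrend. On sets of integers which contain no three terms in
arithmetical progression. \emph{Proc. Natl. Acad. Sci. USA} 32, 1946.

\bibitem{BD} R.~Brockett and D.~Dobkin. On the number of multiplications required for
matrix multiplication. \emph{SIAM J. Comput.} 5, 1976.

\bibitem{BCS} P.~B\"urgisser, M.~Clausen and M.~A.~Shokrollahi. \emph{Algebraic
Complexity Theory}. Springer, 1997.

\bibitem{Cop82} D.~Coppersmith. Rapid multiplication of rectangular matrices.
\emph{SIAM J. Comput.} 11, 1982.

\bibitem{Cop97} D.~Coppersmith. Rectangular matrix multiplication revisited.
\emph{J. Complexity} 13, 1997.

\bibitem{CW} D.~Coppersmith and S.~Winograd. Matrix multiplication via arithmetic
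progressions. \emph{J. Symbolic Comput.} 9, 1990.

\bibitem{FW} Y.~Feng and D.~P.~Woodruff. Fast approximate $\ell_p$ Chamfer distance via
lopsided embeddings and structured JL. arXiv:2611.11151, 2026.

\bibitem{FIKW} I.~Fosli, Y.~Ishai, V.~I.~Kolobov and M.~Wootters. On the download rate
of homomorphic secret sharing. \emph{ITCS}, 2022. arXiv:2111.10126.

\bibitem{GG} O.~Gabber and Z.~Galil. Explicit constructions of linear-sized
superconcentrators. \emph{J. Comput. System Sci.} 22, 1981.

\bibitem{OAI} OpenAI. An upper bound of 9/4 for the matrix multiplication exponent.
Preprint, 2026.

\bibitem{PW} M.~Pilanci and M.~J.~Wainwright. Randomized sketches of convex programs
with sharp guarantees. arXiv:1404.7203, 2014.

\bibitem{Sch} A.~Sch\"onhage. Partial and total matrix multiplication.
\emph{SIAM J. Comput.} 10, 1981.

\bibitem{Val} L.~G.~Valiant. Graph-theoretic properties in computational complexity.
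\emph{J. Comput. System Sci.} 13, 1976.

\bibitem{VXXZ} V.~Vassilevska Williams, Y.~Xu, Z.~Xu and R.~Zhou. New bounds for matrix
multiplication: from alpha to omega. \emph{SODA}, 2024.

\bibitem{Wil} R.~Williams. Faster all-pairs shortest paths via circuit complexity.
\emph{STOC}, 2014.

\end{thebibliography}

\end{document}
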